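\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf On the Length of Simplex Paths for\\ Randomly Perturbed Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.\ } We study the largest number $H$ of pivots that the simplex method can make, under any pivot rule and from any starting vertex, on a linear program with $d$ variables and $n$ constraints perturbed by Gaussian noise of standard deviation $\sigma$. We prove that
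$\bfE[H]\le (n^{d^{1/3}}/\sigma)^{d^{o(1)}}$.
Thus every pivot rule, including Dantzig's rule and the steepest edge rule, has subexponential smoothed complexity. The exponent $1/3$ is exact: for $n=2d$ and $\sigma=d^{-5}$ we give programs which, after perturbation, have with probability at least $1/2$ a vertex from which Dantzig's rule makes $2^{\Omega(d^{1/3})}$ pivots. The main tool is a joint tail bound for the condition numbers of the entries of many simplex dictionaries.
\end{quote}

\section{Introduction}

Fix integers $n>d\ge 2$. This paper concerns the linear program
\begin{equation}\label{lp}
\max\; c\cdot x\qquad\text{subject to}\qquad Ax\le b,
\end{equation}
where $A\in\R^{n\times d}$, $b\in\R^n$ and $c\in\R^d\setminus\{0\}$. The simplex method solves \eqref{lp} by following improving edges of the feasible polyhedron. A \emph{pivot rule} says which edge to take. For Dantzig's original rule and for many others the path can be exponentially long \cite{KM,AZ}.

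Cheung, Cucker and Hauser \cite{CCH} argued that linear programming appears easy because hard instances are too rare to be observed. They proved that for Gaussian $A$ the tails of a condition number $\mathscr C(A)$ decay like $1/t$. Hence $\log\mathscr C(A)$, which bounds the work of interior-point methods, has exponential tails. We ask how far this explanation extends to the simplex method:
\begin{quote}
How long can a simplex path be once the data have been randomly perturbed?
\end{quote}
We use the smoothed model of Spielman and Teng \cite{ST},
\begin{equation}\label{model}
[A\;\,b]=[\bar A\;\,\bar b]+\sigma G,\qquad 0<\sigma\le 1 .
\end{equation}
Here $[\bar A\;\,\bar b]$ is any matrix with entries in $[-1,1]$, the entries of $G$ are independent standard normal variables, and $c$ is fixed. The choice $\bar A=0$, $\bar b=0$ gives the Gaussian model. Let $H$ be the largest number of pivots in a sequence of adjacent bases along which the objective value increases. Almost surely, $H$ bounds every run of the primal or the dual simplex method on \eqref{lp}.

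Polynomial smoothed bounds are known for the shadow vertex rule. For the other classical rules, and hence for $H$, we know of no earlier bound that substantially improves on counting vertices, of which a perturbed cube has $2^d$. Our results are as follows.

\medskip\noindent
{\bf (i)}\quad Theorem~\ref{upper} shows that, with an absolute constant $C$,
\[
\bfE[H]\le\bigl(n^{d^{1/3}}/\sigma\bigr)^{\exp(C\sqrt{\log d})} .
\]
The same bound holds for $H$ itself with probability at least $1-n^{-d}$. If $n$ and $1/\sigma$ are polynomial in $d$, then every pivot rule stops after at most $\exp(d^{1/3+o(1)})$ pivots in expectation.

\medskip\noindent
{\bf (ii)}\quad Theorem~\ref{lower} gives programs with $n=2d$ such that, for $\sigma\le d^{-5}$ and with probability at least $1/2$, Dantzig's rule makes $2^{\Omega(d^{1/3})}$ pivots from a suitable starting vertex.

\medskip\noindent
{\bf (iii)}\quad The two bounds determine the exponent $1/3$, both for the longest path and for Dantzig's rule from its worst start, see Corollary~\ref{exact}.

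\section{Complexity Theoretic Setting}

\subsection{Earlier Work}

The estimates of \cite{CCH} were sharpened by B\"urgisser, Cucker and Lotz \cite{BCL}. A smoothed analysis of Renegar's condition number is due to Dunagan, Spielman and Teng \cite{DST}. These results apply to interior-point methods. A strongly polynomial algorithm for linear programming has recently been announced \cite{SP}. Our subject is the behaviour of the classical pivot rules, which is a separate question.

The probabilistic analysis of the simplex method goes back to Borgwardt \cite{Bor} and Smale \cite{Sma}, who studied parametric rules. Spielman and Teng \cite{ST} proved that a shadow vertex method has polynomial smoothed complexity. After a series of improvements \cite{DH,HLZ}, Bach and Huiberts \cite{BH} reached $O(\sigma^{-1/2}d^{11/4}\log^{7/4}n)$ pivots. These proofs use the fact that the shadow path lies on the boundary of a two-dimensional projection. The lower bounds in \cite{HLZ,BH} are polynomial in $d$ and $1/\sigma$.

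In the worst case, the random facet rules make $2^{O(\sqrt{d\log(1+n/d)})}$ pivots in expectation \cite{Kal,MSW,HZ}. For polynomial $n$ and $1/\sigma$, Theorem~\ref{upper} gives every rule a smaller bound than this on perturbed data. It matters that all entries are perturbed. Noise which preserves zero entries leaves the Klee--Minty examples intact \cite{BBHK}; see also \cite{CY} for policy iteration.

\subsection{Discussion: Outline and Origin of the Method}

A program has exponentially many bases, and typically some of them are exponentially close to being degenerate. So a tail bound for one condition number cannot control all paths. We use a joint bound instead. If $f$ is an entry of a simplex dictionary, viewed as a function of the data, then $\|\nabla\log|f|\|$ is its condition number. We show that the \emph{volume} spanned by any number of these logarithmic gradients has a $1/t$ tail. This is the rate found in \cite{CCH} for $\mathscr C(A)$.

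The exponent comes from the following count. Roughly speaking, a path with $e^T$ pivots yields $T^2$ entries that are independently small, each by a factor $e^{-T}$. This has probability $e^{-T^3}$, and there are at most $n^d$ places where it could begin. Most of the work lies in choosing the entries close enough to one another for a union bound to apply.

Several ingredients are borrowed. Bounding the tails of condition numbers by algebraic degree goes back to Demmel \cite{Dem}. Weighing the rank of a sequence of small improvements against the number of such sequences is the method of smoothed local search \cite{ER,ABPW}; there the improvements are linear in the data. Lemma~\ref{split} is in the spirit of the Sauer--Shelah lemma. The lower bound combines a variant of the Klee--Minty cube due to Kitahara and Mizuno \cite{KiM} with the second moment argument for number partitioning \cite{KKLO}.

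\section{Dictionaries, Paths and Notation}\label{notation}

Rescaling $c$, we assume $\|c\|_\infty=1$. All other norms are Euclidean or spectral unless indicated, logarithms are natural, and the constants in $O(\cdot)$ are absolute. Until the end of Section~\ref{thin} we assume that $d$ exceeds a large absolute constant, and we put
\[
k=\lceil d^{1/3}\rceil,\qquad N=n^k/\sigma,\qquad
L=\bigl\lceil e^{\sqrt{\log k}}\,\bigr\rceil,\qquad
\Theta=N^{L^5},\qquad R=100k^2 .
\]

\paragraph{Bases.}
A \emph{basis} is any set $B$ of $d$ row indices. Feasibility plays no role in the upper bound. The distance between two bases is $|B\setminus B'|$, and bases at distance one are \emph{adjacent}. A ball of radius $\rho$ contains at most $n^{2\rho}$ bases.

For a set $\cB$ of bases, let $U(\cB)$ be their union and $I(\cB)$ their intersection. The \emph{spread} of $\cB$ is $|U(\cB)\setminus I(\cB)|$. The \emph{length} of $\cB$ is the least number of edges in a connected subgraph of the adjacency graph that contains $\cB$.

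\paragraph{Dictionaries.}
Let $a_i$ be the $i$th row of $A$, and let $A_B$ consist of the rows indexed by $B$. Almost surely every $A_B$ is invertible. Let $K_B\in\R^{d\times n}$ be $A_B^{-1}$ with zero columns inserted outside $B$. Define
\[
x_B=K_Bb,\quad \hat x_B=(x_B,-1),\quad y_B=K_B^\T c,\quad s_B=b-Ax_B,\quad z_B=c\cdot x_B .
\]
The vector $y_B$ vanishes outside $B$, and $s_B$ vanishes on $B$. Since $A^\T y_B=c$, we have
\begin{equation}\label{gap}
z_B=y_B\cdot b,\qquad z_B-z_{B'}=y_B\cdot s_{B'} .
\end{equation}
When $B$ is understood we omit the subscript. For $j\in B$ and $i\notin B$ put
\[
u_j=Ke_j,\qquad w_i=e_i-K^\T a_i,\qquad \tau_{ij}=a_i\cdot u_j .
\]
Then $A^\T w_i=0$, and $w_i$ is supported on $B\cup\{i\}$. The numbers $y_j$, $s_i$ and $\tau_{ij}$ are the \emph{entries} of the dictionary of $B$. We regard them as functions of $[A\;\,b]$. From $dK=-K\,(dA)\,K$ we obtain
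\begin{equation}\label{grad}
\nabla y_j=-y\,(u_j,0)^\T,\qquad
\nabla s_i=-w_i\,\hat x^\T,\qquad
\nabla\tau_{ij}=w_i\,(u_j,0)^\T .
\end{equation}
Gradients are treated as vectors in $\R^{n(d+1)}$. The \emph{logarithmic gradient} of an entry $f$ is $\nabla f/f$.

\paragraph{Pivots and paths.}
A \emph{pivot} $\pi=(B,B')$ is an ordered pair of adjacent bases, called its \emph{ends}. Suppose $B'=B\setminus\{j\}\cup\{i\}$. Using the dictionary of $B$, put
\[
\xi_\pi=u_j/y_j,\qquad \zeta_\pi=w_i/s_i .
\]
Multiplication by $A_{B'}$ shows that $K_{B'}=K_B+u_jw_i^\T/\tau_{ij}$. Hence $z_{B'}-z_B=y_js_i/\tau_{ij}$ and
\begin{equation}\label{update}
K_{B'}-K_B=(z_{B'}-z_B)\,\xi_\pi\zeta_\pi^\T .
\end{equation}
Note that $\xi_\pi$ is orthogonal to the rows in $B\cap B'$, and that $\zeta_\pi$ is supported on $B\cup B'$.

A \emph{path} is a sequence of successively adjacent bases along which $z_B$ strictly increases. Thus $H$ is the largest number of pivots in a path, and $H\le n^d$.

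For $h\le\min(d,n-d)$, let $\alpha_h(B)$ be the $h$th smallest of the numbers $|y_j|$, $j\in B$. Let $\beta_h(B)$ be the $h$th smallest of the numbers $|s_i|$, $i\notin B$. The \emph{relative progress} of a pivot $\pi=(B,B')$ of a path is
\[
p_h(\pi)=\min\Bigl\{1,\ \frac{z_{B'}-z_B}{\alpha_h(B)\beta_h(B)}\Bigr\}.
\]
A path is \emph{$h$-thin} if $\sum_\pi p_h(\pi)\le\Theta^{-3}$. Statements involving $h$ presuppose $h\le\min(d,n-d)$.

\paragraph{Two facts from linear algebra.}
A sequence of vectors is \emph{$T$-independent modulo} a subspace $\cU$ if each vector has distance at least $T$ from the span of $\cU$ and its predecessors. When $\cU=0$ we simply say \emph{$T$-independent}. This property survives deleting vectors, and multiplying vectors by scalars of modulus at least one. A $T$-independent sequence of $q$ vectors spans a parallelepiped of $q$-dimensional volume at least $T^q$.

Given $n$ linear forms $f_i$ on a space $\cV$ and a threshold $t$, the \emph{pattern} of $v\in\cV$ is the set $\{i:|f_i(v)|\le t\}$. It is constant on each face of an arrangement of $2n$ hyperplanes. So the number of patterns is at most
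\begin{equation}\label{patterns}
\sum_{j\le\dim\cV}2^j\binom{2n}{j}\le(4n+1)^{\dim\cV}.
\end{equation}

\section{The Perturbed Input}

This section contains all the probability theory needed for the upper bound.

\begin{proposition}\label{regular}
There is an absolute constant $C_0$ such that, with probability at least $1-n^{-d}$, the following hold.
\begin{itemize}
\item[(R1)] $\|[A\;\,b]\|\le n^2$. All dictionary entries and all values $z_B$ have modulus in $[2^{-N},2^N]$.
\item[(R2)] Take any $q\ge1$ entries, from bases that form a set of length $\ell$. Their logarithmic gradients span a $q$-dimensional volume of at most $N^{C_0(q+(d+\ell)/k)}$.
\item[(R3)] Take any $q\ge1$ pivots, whose ends form a set $\cB$ of length $\ell$. Let $Z$ be a set of row indices with $2q\le|Z|$ and $d+\ell\le k|Z|$.

If $Z\cap U(\cB)=\emptyset$, then $\|A_Z\xi\|\ge N^{-C_0}\|\xi\|$ for all $\xi$ in the span of the $\xi_\pi$.

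If $Z\subseteq I(\cB)$, then $\|\zeta_Z\|\ge N^{-C_0}\|\zeta\|$ for all $\zeta$ in the span of the $\zeta_\pi$, where $\zeta_Z$ is the restriction of $\zeta$ to $Z$.
\end{itemize}
\end{proposition}

\begin{proof}
(R1). Gaussian concentration shows that the norm bound fails with probability $e^{-\Omega(n^4)}$. By Cramer's rule, each number in question is, up to sign, a quotient of two determinants of the forms
\[
\det A_B,\qquad
\det\begin{pmatrix}A_{B\setminus\{j\}}\\ c^\T\end{pmatrix},\qquad
\det[A\;\,b]_{B\cup\{i\}},\qquad
\det\begin{pmatrix}A_B&b_B\\ c^\T&0\end{pmatrix}.
\]
There are at most $4n^{d+1}$ of these. Under the norm bound each has modulus at most $n^{2d+2}$.

Each determinant is a homogeneous polynomial of degree at most $d+1$ in the random data. It is affine in each variable and has a coefficient $\pm1$. Differentiating in turn with respect to the variables of that monomial leads to the constant $\pm1$. If a polynomial $f$ is affine in one variable, with derivative $f'$, then conditioning on the other variables gives $\bfP[|f|<t|f'|]\le t/\sigma$. So for $t\le1$ the determinant has modulus at least $t^{d+1}$, except with probability $(d+1)t/\sigma$. Taking $t=\sigma n^{-3d}$ proves (R1) with failure probability at most $n^{-d}/3$.

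\smallskip
(R2). We may assume $q\le n(d+1)\le n^2$, since otherwise the volume is zero. Fix entries $f_1,\dots,f_q$ and let $F=(\log|f_1|,\dots,\log|f_q|)$. Suppose that the volume exceeds $V$. By the Cauchy--Binet formula, one of the at most $n^{2q}$ maximal minors of the Jacobian of $F$ has modulus greater than $V/n^q$.

Fix that minor, and condition on all the data except its $q$ variables. Let $\Omega\subseteq\R^q$ be the set where (R1) holds and the minor is this large. Then $F(\Omega)\subseteq[-N,N]^q$. Prescribing $F$ and the signs of the $f_i$ gives $q$ polynomial equations of degree at most $d+1$, whose solutions in $\Omega$ are nonsingular. By B\'ezout's inequality, each point has at most $(2d+2)^q$ preimages in $\Omega$. The area formula now bounds the Lebesgue measure of $\Omega$ by $(2N(2d+2)n)^q/V$. The conditional density is at most $\sigma^{-q}$. Therefore
\begin{equation}\label{tail}
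\bfP[\text{(R1) holds and the volume exceeds }V]\le N^{O(q)}/V .
\end{equation}

A set of bases of length $\ell$ lies on a closed walk with $2\ell$ steps. Here $\ell\le qd\le n^3$, so there are at most $n^{d+4\ell}N^{O(q)}$ choices of entries with given $q$ and $\ell$. Apply \eqref{tail} with $V=N^{C_0q}n^{C_0(d+\ell)}$ and sum over all choices. For large $C_0$ the total is at most $n^{-d}/3$.

\smallskip
(R3). Let $\nu=|Z|$. Consider a $\nu\times q'$ matrix, $q'\le\nu/2$, with independent normal entries of variance $\sigma^2$ and arbitrary means. If its least singular value is below $\epsilon$, then some column is within $\epsilon\sqrt{q'}$ of the span of the others. That span has codimension greater than $\nu/2$. For $\epsilon\le\sigma/n$ the probability is therefore at most
\begin{equation}\label{sv}
n\,(n\epsilon/\sigma)^{\nu/2}.
\end{equation}

Fix the pivots and $Z$. If $Z\cap U(\cB)=\emptyset$, then the span of the $\xi_\pi$ is independent of $A_Z$. So \eqref{sv} applies to the restriction of $A_Z$ to this span.

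Suppose $Z\subseteq I(\cB)$. Condition on $A_Z$ and on the projections of the other rows onto $\ker A_Z$. Let $Y$ be the complement of $Z$. For a pivot from $B$ with entering index $i$, the vector $(w_i)_Y$ is the unique linear relation among the projected rows in $(B\setminus Z)\cup\{i\}$ that has coefficient one at $i$. Hence the span $\cV$ of the vectors $(\zeta_\pi)_Y$ is determined by the conditioning.

Let $\Pi$ be the projection onto the row space of $A_Z$. The vectors $\Pi a_i$, $i\in Y$, are still independent Gaussian vectors in that space. So \eqref{sv} applies to the restriction of $\Pi A_Y^\T$ to $\cV$. Suppose that its least singular value is at least $\epsilon$ and that (R1) holds. For $\zeta$ in the span of the $\zeta_\pi$ we have $A^\T\zeta=0$, and thus
\[
\epsilon\|\zeta_Y\|\le\|\Pi A_Y^\T\zeta_Y\|=\|A_Z^\T\zeta_Z\|\le n^2\|\zeta_Z\| .
\]

In both cases $\epsilon=N^{1-C_0}$ gives the assertion. For given $\nu$ there are $N^{O(\nu)}$ choices of the pivots and $Z$, because $q\le\nu$ and $d+\ell\le k\nu$. Summing \eqref{sv} over these choices and over $\nu\ge d/k$ gives at most $n^{-d}/3$ when $C_0$ is large.
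\end{proof}

In the next two sections the data are fixed and satisfy (R1)--(R3).

\section{Dictionaries with Many Small Entries}

We first show that, within a ball, the rows and columns of dictionaries that have many small entries lie near subspaces of low dimension.

\begin{lemma}\label{subspaces}
There is $\Gamma=N^{O(1)}$ with the following property. For every ball of radius $2R$ there are subspaces $\cX,\cY,\cU,\cW$ of dimension less than $k$ such that, for all $B$ in the ball,
\begin{itemize}
\item[(i)] $\dist(y_B,\cY)\le\Gamma\alpha_k(B)$ and $\dist(\hat x_B,\cX)\le\Gamma\beta_k(B)$;
\item[(ii)] $\dist(u_j,\cU)\le\Gamma$ whenever $|\tau_{ij}|\le1$ for at least $k$ indices $i\notin B$;
\item[(iii)] $\dist(w_i,\cW)\le\Gamma$ whenever $|\tau_{ij}|\le1$ for at least $k$ indices $j\in B$.
\end{itemize}
\end{lemma}

\begin{proof}
To construct $\cY$, repeatedly choose a basis $B$ in the ball such that $y_B$ is farther than $\Gamma\alpha_k(B)$ from the span of the vectors already chosen. If this stops after fewer than $k$ choices, let $\cY$ be that span.

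Otherwise take the $k$ smallest entries $y_j$ from each of the first $k$ bases. Consider one of these bases, and let $\Pi$ be the projection onto the orthogonal complement of the earlier vectors $y$. By \eqref{grad}, left multiplication by $\Pi$ annihilates the gradients from the earlier bases. It maps the logarithmic gradients from the present basis to $-(\Pi y)(u_j,0)^\T/y_j$. Each $u_j$ has distance $1/\|a_j\|\ge n^{-2}$ from the span of the others. Hence the $k^2$ logarithmic gradients are $\Gamma n^{-2}$-independent. The bases form a set of length at most $2Rk$, so (R2) gives $\Gamma n^{-2}\le N^{202C_0}$. This fails for a suitable $\Gamma=N^{O(1)}$.

The construction of $\cW$ is identical, using $k$ entries $\tau_{ij}$ of modulus at most one for each chosen $w_i$. For $\cX$ and $\cU$ we use the entries $s_i$ and $\tau_{ij}$ respectively and multiply by the projection on the right. Here each $w_i$ has distance at least one from the span of the others.
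\end{proof}

The \emph{subspaces of a ball of radius $R$} will be those given by Lemma~\ref{subspaces} for the concentric ball of radius $2R$. Parts (ii) and (iii) extend to arbitrary vectors.

\begin{lemma}\label{excess}
Let $B'$ and $B''$ lie in a ball of radius $R$ with subspaces $\cU$ and $\cW$.
\begin{itemize}
\item[(i)] If $S\subseteq B'\cup B''$ and $|S|\ge d+k$, then
$\dist(\xi,\cU)\le n\Gamma\max_{i\in S}|a_i\cdot\xi|$ for all $\xi\in\R^d$.
\item[(ii)] If $S\supseteq B'\cap B''$ and $|S|\le d-k$, then
$\dist(\zeta,\cW)\le n\Gamma\max_{i\notin S}|\zeta_i|$ for all $\zeta\in\ker A^\T$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), choose a basis $B\subseteq S$ that maximises $|\det A_B|$. It lies within $2R$ of the centre. By Cramer's rule, $|\tau_{ij}|\le1$ for all $i\in S\setminus B$ and $j\in B$. Now apply Lemma~\ref{subspaces}(ii) to each term of $\xi=\sum_{j\in B}(a_j\cdot\xi)u_j$.

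For (ii), choose a basis $B\supseteq S$ that maximises $|\det A_B|$. It too lies within $2R$ of the centre, and $|\tau_{ij}|\le1$ for all $i\notin B$ and $j\in B\setminus S$. Apply Lemma~\ref{subspaces}(iii) to each term of $\zeta=\sum_{i\notin B}\zeta_iw_i$.
\end{proof}

The next lemma will allow us to cut any path into few thin pieces.

\begin{lemma}\label{progress}
Every path has the following properties.
\begin{itemize}
\item[(i)] The sum of $p_{k^2}(\pi)$ over all its pivots is at most $N^{O(1)}$.
\item[(ii)] The sum of $p_k(\pi)$ over its pivots that start in a given ball of radius $R$ is at most $N^{O(1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a class of pivots of the path whose initial values $z_B$ lie in an interval of length $\Delta$, and whose initial bases satisfy $\alpha_h\beta_h\ge\omega$. By monotonicity, all but the last of these pivots increase the objective by at most $\Delta$ in total. So the class contributes at most $1+\Delta/\omega$. It suffices to form $N^{O(1)}$ classes, each with $\Delta/\omega\le N^{O(1)}$.

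\smallskip
(i) Let $h=k^2$. Apply (R2), with $\ell=0$, to the $h$ smallest entries $y_j$ of one basis. As in Lemma~\ref{subspaces}, their logarithmic gradients are $\|y\|/(n^2\alpha_h)$-independent. Hence $\|y\|\le N^{O(1)}\alpha_h$. In the same way $1\le\|\hat x\|\le N^{O(1)}\beta_h$. By \eqref{gap},
\[
|z_B|\le n^2\|y\|\le N^{O(1)}\alpha_h\beta_h .
\]
Classify the pivots by the sign of $z_B$ and by $\lfloor\log_2|z_B|\rfloor$. By (R1) there are $O(N)$ classes.

\smallskip
(ii) Round $\alpha_k(B)$ and $\beta_k(B)$ up to powers of two, $\alpha$ and $\beta$. Let $y'\in\cY$ and $x'\in\cX$ be the points nearest to $y_B$ and $\hat x_B$. Classify $B$ by $\alpha$, $\beta$ and the two patterns
\[
\{i:|y'_i|\le\Gamma\alpha\},\qquad \{i:|(a_i,b_i)\cdot x'|\le n^2\Gamma\beta\}.
\]
By (R1) and \eqref{patterns} there are $N^{O(1)}$ classes. By Lemma~\ref{subspaces}(i), the first pattern contains the complement of $B$ and the second contains $B$.

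Let $B$ and $B'$ be in the same class, and let $j\in B\setminus B'$. Then $j$ belongs to both patterns, so $|(y_B)_j|\le2\Gamma\alpha$ and $|(s_{B'})_j|\le2n^2\Gamma\beta$. Only such $j$ contribute to $y_B\cdot s_{B'}$. Thus \eqref{gap} gives $|z_B-z_{B'}|\le4n^3\Gamma^2\alpha\beta$.
\end{proof}

\section{Thin Paths}\label{thin}

Throughout this section $P$ is an $h$-thin path. We say that $P$ \emph{escapes to distance $r$ from} one of its bases $B$ if some later basis of $P$ has distance at least $r$ from $B$.

A \emph{cluster} consists of a basis of $P$, called its \emph{anchor}, a sequence of pivots of $P$, and a \emph{type}, which is either column or row. The \emph{vector} of a pivot $\pi=(B,B')$ in the cluster is
\[
\alpha_h(B)\,\xi_\pi\quad\text{(column type)},\qquad
\beta_h(B)\,\zeta_\pi\quad\text{(row type)}.
\]
The bases of a cluster $Q$ are its anchor and both ends of each of its pivots. The sets $U(Q)$ and $I(Q)$, the spread and the length refer to these bases.

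\subsection{Constructing Clusters}

The following lemma is the source of independent small entries.

\begin{lemma}\label{small}
Let $\cU\subseteq\R^d$ and $\cW\subseteq\R^n$ have dimension at most $k$, and let $1\le m\le k$. Suppose that $P$ escapes to distance $4k$ from $B$. Then $B$ is the anchor of a cluster with $m$ pivots, spread at most $10km$ and length at most $5km$. Its vectors are $\Theta$-independent modulo $\cU$ if it has column type, and modulo $\cW$ if it has row type.
\end{lemma}

\begin{proof}
Let $B^*$ be the first later basis at distance $4k$ from $B$. Go through the pivots from $B$ to $B^*$. Select a pivot whenever its column vector has distance at least $\Theta$ from the span of $\cU$ and the vectors already selected. Separately, do the same with the row vectors and $\cW$.

If either selection reaches $k$ pivots, keep the first $m$. Their ends lie within $4k$ of $B$. So each pivot adds at most $8k+2$ to the spread and at most $4k+1$ to the length.

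Otherwise, all column vectors are within $\Theta$ of one subspace of dimension less than $2k$, and the same holds for the row vectors. Let $\Pi$ and $\Pi'$ project onto the orthogonal complements of these subspaces. Summing \eqref{update} along the path gives
\[
\|\Pi(K_{B^*}-K_B)\Pi'\|\le\Theta^2\sum_\pi p_h(\pi)\le\Theta^{-1}.
\]
Hence $A(K_{B^*}-K_B)$ is within $n^2/\Theta<1$ of a matrix of rank less than $4k$. But its submatrix with rows and columns in $B^*\setminus B$ is the identity matrix of order $4k$. This is a contradiction.
\end{proof}

To use clusters that lie far apart in (R2), we need the number of their pivots to grow with the distance between them. Put $r_l=10k^2(11L)^l$ for $l\ge0$.

\begin{lemma}\label{large}
Suppose that $P$ escapes to distance $r_l$ from $B$. Then $B$ is the anchor of a cluster with $kL^l$ pivots, spread at most $r_l$ and length at most $2Lr_l$, whose vectors are $\Theta N^{-(C_0+1)l}$-independent.
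\end{lemma}

\begin{proof}
The case $l=0$ is Lemma~\ref{small}. Assume the statement for $l$ and write $r=r_l$. Let $B^*$ be the first basis after $B$ at distance $r_{l+1}=11Lr$ from $B$.

We choose $2L$ clusters of level $l$ in turn. Let $U$ and $I$ be the union and the intersection of $B$ and all bases of the clusters chosen so far. The next anchor is the first basis $B'$ after $B$ such that
\[
|B'\setminus U|=2r\qquad\text{or}\qquad|I\setminus B'|=2r .
\]
Both counts vanish at $B$ and change by at most one in a pivot, so both are at most $2r$ at $B'$. Each new cluster therefore increases $|U\setminus I|$ by at most $5r$, and $|U\setminus I|\le10Lr$ throughout. It follows that $|B^*\setminus U|\ge Lr\ge2r$, so $B'$ exists and comes no later than $B^*$. Also $B'$ is within $10Lr$ of $B$, so $P$ escapes to distance $r$ from $B'$. The induction hypothesis thus supplies a cluster $Q$ anchored at $B'$.

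The spread of $Q$ is at most $r$. Hence there is a set $Z$ of $r$ indices such that either
\begin{itemize}
\item $Z$ is contained in every basis of $Q$ and meets no basis of an earlier cluster, or
\item $Z$ is contained in every basis of the earlier clusters and meets no basis of $Q$.
\end{itemize}

Keep $L$ of the clusters that have the same type, and concatenate their pivots. With anchor $B$, the result has spread at most $r_{l+1}$ and length at most
\[
L(2Lr+r_{l+1})\le2Lr_{l+1}=22L^2r .
\]

It remains to check independence. Let $\cV$ be the span of the vectors of a kept cluster $Q$, and $\cV'$ the span of the vectors of the earlier kept clusters. Let $\Phi$ be the map $\xi\mapsto A_Z\xi$ for column type, and $\zeta\mapsto\zeta_Z$ for row type. By the remark after \eqref{update}, $\Phi$ annihilates one of $\cV$ and $\cV'$. Property (R3) applies to the other, because $2kL^{l+1}\le r$ and $d+22L^2r\le kr$ for large $d$.

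Since $\|\Phi\|\le n^2\le N$, the sine of the smallest angle between $\cV$ and $\cV'$ is at least $N^{-C_0-1}$. Thus $\dist(v,\cV')\ge N^{-C_0-1}\|v\|$ for all $v\in\cV$. Apply this to the difference between a vector of $Q$ and any linear combination of its predecessors in $Q$. We find that concatenation reduces the constant of independence by a factor of at most $N^{C_0+1}$.
\end{proof}

\subsection{Combining Distant Clusters}

By \eqref{grad}, each gradient is a product of two vectors. So far we have used the independence of only one of the factors. The other factor lets us use $k$ times as many entries.

\begin{lemma}\label{split}
Let $\rho\ge4h$. Let $\cF$ be a family of at least $2N^2$ clusters of the same type, each of spread at most $\rho/4$, whose anchors have pairwise distances greater than $\rho$. Then there are disjoint subfamilies $\cF_1,\dots,\cF_k$, each with at least $|\cF|/N^2$ members, and one can delete at most half of the pivots from each of their clusters, so that the following holds.

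From the remaining pivots of each $\cF_e$, choose a nonempty sequence whose vectors are $T$-independent. If $q$ pivots are chosen in all, and their ends form a set of length $\ell$, then
\begin{equation}\label{final}
T\le n^2N^{C_0(1+(d+\ell)/(kq))}.
\end{equation}
\end{lemma}

\begin{proof}
For column type, call an index $i$ \emph{null} for a cluster $Q$ if $i\notin U(Q)$. Call it \emph{strong} for $Q$ if $i\in I(Q)$ and $|y_i|\ge\alpha_h$ at the initial bases of at least half of the pivots of $Q$. For row type, \emph{null} means $i\in I(Q)$. \emph{Strong} then means that $i\notin U(Q)$ and $|s_i|\ge\beta_h$ for at least half of the pivots.

For distinct $Q,Q'\in\cF$, both $I(Q)\setminus U(Q')$ and $I(Q')\setminus U(Q)$ have more than $\rho/2\ge2h$ elements. At any one basis, fewer than $h$ entries fall below the threshold $\alpha_h$, or $\beta_h$ respectively. So fewer than $2h$ indices do so for more than half of the pivots of $Q$. Hence some index is strong for $Q$ and null for $Q'$.

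Now average over the ordered pairs in a subfamily of size $M\ge2$. Some index serves at least $M(M-1)/n$ pairs. It is then strong for at least $M/(2n)$ clusters and null for at least $M/(2n)$ clusters. Let $i_1$ be such an index for $\cF$, and let $\cF_1$ consist of the clusters for which it is strong. Repeat the argument among the clusters for which $i_1$ is null, and so on. Since $(2n)^k\le N^2$, we obtain indices $i_1,\dots,i_k$ and subfamilies of the required size. The index $i_e$ is strong on $\cF_e$ and null on $\cF_{e+1},\dots,\cF_k$. In $\cF_e$, delete the pivots at which the entry with index $i_e$ is below the threshold.

For column type, assign to a chosen pivot the entry $y_j$ of its leaving index. The logarithmic gradient is $-y(\xi_\pi,0)^\T$. Let $\Phi_e$ extract row $i_e$ of a matrix. For row type, assign the entry $s_i$ of the entering index. The logarithmic gradient is $-\zeta_\pi\hat x^\T$. Let $\Phi_e$ multiply a matrix by the vector $(a_{i_e},b_{i_e})$.

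In both cases $\|\Phi_e\|\le n^2$, and the image of the logarithmic gradient is $-y_{i_e}(\xi_\pi,0)$ or $s_{i_e}\zeta_\pi$. This image is zero for pivots from $\cF_{e+1},\dots,\cF_k$. For a pivot from $\cF_e$ it is the vector of the pivot times a scalar of modulus at least one. Listed in the order $\cF_k,\dots,\cF_1$, the $q$ logarithmic gradients are therefore $Tn^{-2}$-independent. Now (R2) gives \eqref{final}.
\end{proof}

Call a set of bases \emph{$\rho$-scattered} if it lies in a ball of radius $2\rho$ and its pairwise distances exceed $\rho$.

\begin{proposition}\label{scattered}
Suppose that either $h=k^2$ and $\rho\ge R$, or $h=k$ and $50k\le\rho\le R/2$. Then every $\rho$-scattered set of bases of $P$ has at most $N^{O(1)}$ elements.
\end{proposition}

\begin{proof}
Suppose that there is a $\rho$-scattered set with more than $N^{C_1}$ elements, where $C_1$ is a large absolute constant. The path escapes to distance $\rho$ from each of them except the last.

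\smallskip
\emph{The case $h=k^2$.} Here $\rho<d$. Let $l$ be maximal with $r_l\le\rho/4$, so that $\rho<44Lr_l$. From $(11L)^l\le k$ we get $l\le\log L$ and $11^l\le L^3$.

Attach a cluster from Lemma~\ref{large} to each element but the last, and apply Lemma~\ref{split} to the clusters of the more frequent type. From each $\cF_e$ choose the remaining pivots of a single cluster. Joining the anchors to the centre of the ball, we find
\[
q\ge k^2L^l/2,\qquad \ell\le k(2Lr_l+2\rho)\le1800L^4kq,\qquad d\le2kq .
\]
Thus \eqref{final} gives $\Theta N^{-(C_0+1)l}\le N^{O(L^4)}$. This contradicts $\Theta=N^{L^5}$.

\smallskip
\emph{The case $h=k$.} The set lies in a ball of radius $R$. Let $\cU$ and $\cW$ be the subspaces of that ball. Put $m=\min\{k,\lfloor\rho/(40k)\rfloor\}$, so that $40km\le\rho\le80km$. Attach a cluster with $m$ pivots from Lemma~\ref{small} to each element but the last, and apply Lemma~\ref{split} to those of the more frequent type. From now on a cluster consists of its remaining pivots.

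We claim that each $\cF_e$ contains clusters with at least $k$ pivots in total whose concatenated vectors are $\Theta/\Gamma'$-independent, where $\Gamma'=3n^3\Gamma$.

Consider column type. Suppose that fewer than $k$ pivots have been chosen, and let $\cV$ be the span of $\cU$ and their vectors. Then $\dim\cV\le2k$. Call a cluster $Q$ \emph{blocked} if the span of its vectors contains a $\xi$ with
\[
\dist(\xi,\cV)\le1,\qquad\dist(\xi,\cU)=\Gamma' .
\]
For a blocked cluster, fix such a $\xi$, let $\xi'$ be its nearest point in $\cV$, and form the pattern $\{i:|a_i\cdot\xi'|\le n^2\}$. This pattern contains $I(Q)$, since $\xi$ is orthogonal to those rows.

Suppose that another blocked cluster $Q'$ has the same pattern. Then $|a_i\cdot\xi|\le2n^2$ for all $i$ in $S=I(Q)\cup I(Q')$. The set $S$ lies in the union of the two anchors and has at least $d+\rho/2\ge d+k$ elements. Lemma~\ref{excess}(i) gives $\dist(\xi,\cU)\le2n^3\Gamma<\Gamma'$, which is false. So blocked clusters have distinct patterns. By \eqref{patterns} there are at most $(4n+1)^{2k}\le N^4$ of them.

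Hence $\cF_e$ contains a cluster that is not blocked. Every $\xi$ in the span of its vectors satisfies $\dist(\xi,\cV)\ge\dist(\xi,\cU)/\Gamma'$. Its vectors are $\Theta$-independent modulo $\cU$, so they are $\Theta/\Gamma'$-independent modulo $\cV$. We append this cluster and continue.

For row type, replace $\cU$ by $\cW$ and use the pattern $\{i:|\zeta'_i|\le1\}$, which contains the complement of $U(Q)$. If $Q$ and $Q'$ have the same pattern, then $|\zeta_i|\le2$ outside $S=U(Q)\cap U(Q')$. This set contains the intersection of the two anchors and has at most $d-\rho/2$ elements. Lemma~\ref{excess}(ii) gives the same contradiction. This proves the claim.

We have now chosen $q\ge k^2$ pivots. Each chosen cluster contributes at least $m/2$ pivots and at most $5km+2\rho\le165km$ to the length. So $d+\ell=O(kq)$, and \eqref{final} gives $\Theta/\Gamma'\le N^{O(1)}$. This is again a contradiction.
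\end{proof}

\section{Upper Bounds on Path Length}

We can now bound all paths at once.

\begin{theorem}\label{upper}
There is an absolute constant $C$ with the following property. Let $n>d\ge2$, let $c\ne0$, let $[A\;\,b]$ be distributed as in \eqref{model}, and put
\[
M=\bigl(n^{d^{1/3}}/\sigma\bigr)^{\exp(C\sqrt{\log d})}.
\]
Then $\bfP[H>M]\le n^{-d}$ and $\bfE[H]\le M$.
\end{theorem}

\begin{proof}
If $d$ is bounded or $n-d<k$, then counting bases suffices. Otherwise assume (R1)--(R3) and consider any path. We use two observations.

First, a path with $\sum_\pi p_h(\pi)\le S$ can be cut into at most $1+S\Theta^3$ paths that are $h$-thin and together contain all its bases. To see this, extend each piece as far as possible. Each piece but the last, together with the pivot that follows it, then contributes more than $\Theta^{-3}$ to the sum.

Second, under the hypotheses of Proposition~\ref{scattered}, the bases of a thin path in a ball of radius $2\rho$ are covered by $N^{O(1)}$ balls of radius $\rho$. As centres, take a maximal subset of these bases with pairwise distances greater than $\rho$.

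By Lemma~\ref{progress}(i), our path can be cut into $N^{O(1)}\Theta^3$ pieces that are $k^2$-thin. Halving the radius $O(\log d)$ times, we cover each piece by $N^{O(\log d)}$ balls of radius $R$. If $n-d<k^2$ we omit this step, because all bases then lie in a single ball of radius $R$.

By Lemma~\ref{progress}(ii), each piece satisfies $\sum_\pi p_k(\pi)\le N^{O(\log d)}$. So it can be cut further into $N^{O(\log d)}\Theta^3$ pieces that are $k$-thin. Halve the radius another $O(\log d)$ times. Each of these smaller pieces is then covered by $N^{O(\log d)}$ balls of radius at most $100k$. Such a ball contains at most $n^{200k}\le N^{200}$ bases. Altogether,
\[
H\le N^{O(\log d)}\Theta^6=N^{O(L^5)}.
\]
Since $N\le(n^{d^{1/3}}/\sigma)^2$ and $L=\exp(O(\sqrt{\log d}))$, this is at most $M-1$ for large $C$. Proposition~\ref{regular} gives the tail bound. The exceptional event contributes at most one to $\bfE[H]$, because $H\le n^d$.
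\end{proof}

\section{Lower Bounds on Path Length}

At a feasible basis, the \emph{reduced cost} of $j\in B$ is $-y_j$. It is the increase of the objective per unit of slack in constraint $j$. Dantzig's rule releases a constraint with the largest positive reduced cost.

We construct a polytope with exponentially many faces that are copies of one Klee--Minty cube. On at least one of these faces the noise cancels almost exactly.

\begin{theorem}\label{lower}
There is a constant $c_0>0$ such that for every large $d$ there are data $\bar A,\bar b,c$ with $n=2d$ and the following property. For every $0<\sigma\le d^{-5}$, with probability at least $1/2$, the perturbed program has a feasible basis from which Dantzig's rule makes at least $2^{\lfloor c_0d^{1/3}\rfloor}-1$ pivots.
\end{theorem}

\begin{proof}
Let $r=\lfloor c_0d^{1/3}\rfloor$ and $m=\lfloor(d-r)/(r+1)\rfloor$, so that $r^2/m\le2c_0^3$ for large $d$. The variables are $t\in\R^r$ and $v\in\R^{d-r}$. The objective is $t_1+\dots+t_r$.

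\smallskip
\emph{The unperturbed program.} With $\lambda_i=3-i/r$, the \emph{cube constraints} are
\[
\frac{t_i}{\lambda_i}\ge0,\qquad
\frac{1}{\lambda_i}\Bigl(5^{i-r}-t_i-2\sum_{j<i}t_j\Bigr)\ge0\qquad(1\le i\le r).
\]
Put $\theta_0=1$ and $\theta_j=1+t_j$ for $1\le j\le r$. Divide the coordinates of $v$ into blocks $0,\dots,r$ of size $m$, with at most $r$ coordinates left over. The \emph{side constraints} are $-\theta_j\le v_l\le\theta_j$ for $l$ in block $j$, and $-\theta_0\le v_l\le\theta_0$ for the leftover coordinates. There are $2d$ constraints, and all coefficients lie in $[-1,1]$.

A sign vector $\varepsilon\in\{\pm1\}^{m(r+1)}$ selects the side constraints $v_l=\varepsilon_l\theta_j$, with the upper bound for the leftover coordinates. A vector $\kappa\in\{0,1\}^r$ selects the first cube constraint of index $i$ if $\kappa_i=0$, and the second otherwise. Together they form a basis $B(\varepsilon,\kappa)$.

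At its vertex we have $0\le t_i\le5^{i-r}$. Every other cube constraint has slack at least $5^{-r}/2$, and every other side constraint has slack at least $2$. The inverse of the basis matrix has entries $O(1)$. Indeed, up to a constant term, the partial sum $t_1+\dots+t_i$ equals $\pm(t_1+\dots+t_{i-1})$ plus a bounded multiple of the $i$th selected slack.

Eliminating $t_r,\dots,t_1$ from the objective shows that the $i$th selected cube constraint has reduced cost
\begin{equation}\label{costs}
\lambda_i(-1)^{\kappa_i+\dots+\kappa_r}.
\end{equation}
The side constraints have reduced cost zero.

\smallskip
\emph{Choice of the face.} With probability $1-o(1)$ we have $\|G\|\le d$. Condition on the rows of $G$ that belong to the side constraints, and assume that they form a matrix of norm at most $d$. Let $G'$ consist of the other $2r$ rows.

Suppose that the perturbed side constraints selected by $\varepsilon$ are tight. Then $(t,v,-1)=V_\varepsilon\theta$ for a $(d+1)\times(r+1)$ matrix $V_\varepsilon$ that does not depend on $G'$. In Frobenius norm, $V_\varepsilon$ is within $O(\sigma d^{3/2})$ of its unperturbed value. In the unperturbed matrix, the row of a coordinate $l$ in block $j$ is $\varepsilon_le_j^\T$. The squared norms of all the other rows sum to $O(r)$.

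Let $\eta=5^{-r}$, and call $\varepsilon$ \emph{good} if all entries of $G'V_\varepsilon/\sqrt m$ lie in $[-\eta,\eta]$. Let $X$ be the number of good sign vectors. For two sign vectors, let $\gamma_j$ be the average of $\varepsilon_l\varepsilon'_l$ over block $j$.

The rows of $G'[V_\varepsilon\;\,V_{\varepsilon'}]/\sqrt m$ are independent centred Gaussian vectors. By the description of $V_\varepsilon$, their covariance matrix differs by $O(r/m)$ in trace norm from
\[
\begin{pmatrix}I&D\\ D&I\end{pmatrix},\qquad D=\operatorname{diag}(\gamma_0,\dots,\gamma_r).
\]
Put $\omega=(2\eta/\sqrt{2\pi})^{2r}$. Integrating the Gaussian density over a small cube gives
\[
\bfP[\varepsilon\text{ is good}]\ge(1-o(1))\,e^{-O(r^2/m)}\,\omega^{r+1}.
\]

For a pair of sign vectors, let $J=\{j:|\gamma_j|\le1/2\}$. Keep all the conditions on $\varepsilon$, but only those conditions on $\varepsilon'$ that concern columns in $J$. The corresponding principal submatrix of the displayed matrix has eigenvalues at least $1/2$ and determinant $\prod_{j\in J}(1-\gamma_j^2)$. Bounding the density by its maximum, we get
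\[
\bfP[\varepsilon\text{ and }\varepsilon'\text{ are good}]
\le e^{O(r^2/m)}\,\omega^{r+1+|J|}\prod_{j\in J}(1-\gamma_j^2)^{-r}.
\]

For a uniformly random pair, the $\gamma_j$ are independent averages of $m$ random signs. Thus $\bfP[|\gamma_j|>1/2]\le2e^{-m/8}$ and $\bfE[e^{2r\gamma_j^2}]\le(1-4r/m)^{-1/2}$. Also $(1-\gamma_j^2)^{-r}\le e^{2r\gamma_j^2}$ for $j\in J$. Therefore
\[
\frac{\bfE[X^2]}{\bfE[X]^2}\le(1+o(1))\,e^{O(r^2/m)}
\Bigl((1-4r/m)^{-1/2}+2e^{-m/8}/\omega\Bigr)^{r+1}.
\]
We have $1/\omega=e^{O(r^2)}$. So the right-hand side is at most $3/2$ if $c_0$ is small and $d$ is large. The Cauchy--Schwarz inequality gives $\bfP[X>0]\ge2/3$. Hence, with probability at least $1/2$, a good $\varepsilon$ exists and $\|G\|\le d$.

\smallskip
\emph{The run of the simplex method.} Fix a good $\varepsilon$, and restrict the program to the affine space where its side constraints are tight. There the noise changes the slacks of the cube constraints by $-\sigma G'V_\varepsilon\theta$. As an affine function of $t$, this has coefficients $O(\sigma d\eta)$. At the vertex of $B(\varepsilon,\kappa)$, the cube slacks therefore change by $O(r^3\sigma d\eta)=o(\eta)$. The side slacks change by $o(1)$. So all $2^r$ bases $B(\varepsilon,\kappa)$ remain feasible and nondegenerate. In particular, releasing the $i$th cube constraint leads to the basis in which $\kappa_i$ is flipped.

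The unperturbed basis matrices have inverses of norm $O(d)$, and the noise has norm at most $\sigma d$. Hence the reduced costs change by $O(\sigma d^{7/2})=o(1/r)$. By \eqref{costs}, Dantzig's rule flips $\kappa_i$ for the least $i$ such that $\kappa_i+\dots+\kappa_r$ is even.

Regard the parities of these sums as the binary digits of an integer, with $i=1$ least significant. The flip changes the digits $1,\dots,i$, and so increases the integer by one. Starting from $\kappa=0$, the rule thus makes at least $2^r-1$ pivots.
\end{proof}

\section{The Exact Exponent}

Let $S(n,d,\sigma)$ be the supremum of $\bfE[H]$ over all admissible $\bar A$, $\bar b$ and $c$. Define $S_D(n,d,\sigma)$ in the same way, with $H$ replaced by the largest number of pivots that Dantzig's rule makes from a feasible basis. This number is taken to be zero if there is no such basis.

\begin{corollary}\label{exact}
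For every fixed $\gamma\ge5$, as $d\to\infty$,
\[
S(2d,d,d^{-\gamma})=\exp\bigl(d^{1/3+o(1)}\bigr)
\qquad\text{and}\qquad
S_D(2d,d,d^{-\gamma})=\exp\bigl(d^{1/3+o(1)}\bigr).
\]
\end{corollary}

\begin{proof}
We have $S_D\le S$. Theorem~\ref{upper} bounds $S$ from above, and Theorem~\ref{lower} bounds $S_D$ from below.
\end{proof}

\section{Final Remarks}

The starting vertex in Theorem~\ref{lower} depends on the perturbation. The theorem shows that $1/3$ is the best exponent for a bound valid from every start. It makes no claim about a start that is fixed in advance.

Theorem~\ref{upper} covers the centred Gaussian model, but our lower bound uses a specially chosen centre. We do not know whether $1/3$ is also the exact exponent when $\bar A=0$ and $\bar b=0$.

\end{document}
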